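\documentclass[11pt,a4paper]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\parskip\medskipamount

\newtheorem{theorem}{Theorem}[section]
\newtheorem{Main}{Main Result}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\up}[1]{{}^*\!#1}
\newcommand{\uR}{{}^*\R}
\newcommand{\Cone}{\mathrm{Cone}}
\newcommand{\eps}{\varepsilon}

\title{\bf $\Lambda$--buildings and a uniform Tits alternative}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a uniform Tits alternative for groups acting on affine buildings, without assuming linearity, local finiteness or discreteness. If a finitely generated group acts with stabilizers of order at most $b$ and is not virtually abelian, then for every generating set two words of bounded length generate a free group of rank two. The bound depends only on $b$ and the type of the building. For arbitrary actions, either two words of length bounded in terms of the type alone generate a free semigroup of rank two, or a subgroup of bounded index translates a flat. Both results come from a dichotomy for groups acting on ultraproducts of buildings, which we prove by changing base one scale at a time. Applications include uniform exponential growth, uniform non-amenability and a quantitative fixed point theorem.
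\end{abstract}

\section{Introduction}

Groups acting freely and without inversions on $\Lambda$--trees satisfy a very strong form of the Tits alternative. Any two elements either commute or generate a free group of rank two. This is due to Harrison for $\Lambda=\R$, and to Chiswell and Urba\'nski--Zamboni in general, see \cite{Ch}.

The higher dimensional counterparts of $\Lambda$--trees are the $\Lambda$--buildings of Bennett \cite{Be}, used by Kramer and Tent \cite{KT} in their proof of the Margulis conjecture. Schwer and Struyve \cite{SS} constructed base change functors for these spaces and showed that their fibers are again buildings. They also showed that ultraproducts of buildings are $\Lambda$--buildings, and they proposed to study group actions by reducing to $\R$--buildings, one scale after another. We follow this proposal to extend Harrison's theorem to affine buildings of every dimension, with words of bounded length in place of the generators.

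For linear groups such statements are known. The alternative of Tits \cite{Ti} was made uniform in the generating set by Eskin, Mozes and Oh \cite{EMO} for free semigroups and by Breuillard and Gelander \cite{BG} for free groups. Breuillard \cite{Br} obtained a bound depending only on the dimension. But groups acting on affine buildings are often not linear. Examples are the lattices of exotic $\tilde A_2$--buildings \cite{BCL} and the simple lattices in products of trees \cite{BM}.

Osajda and Przytycki \cite{OP} proved the Tits alternative, without a bound on word length, for two-dimensional CAT(0) complexes and stabilizers of bounded order. Le Bars, L\'ecureux and Schillewaert have studied type $\tilde A_2$ by random walks. Free semigroups on short words are known for trees \cite{BdH,BF} and for free actions on CAT(0) square complexes \cite{KS}. We know of no earlier uniform result of either kind covering the lattices of exotic buildings.

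\subsection{Our main results}

Generating sets $S$ are finite, symmetric and contain $1$, so $S^N$ is the set of elements of word length at most $N$. Two elements are \emph{independent} if they freely generate a free group, and \emph{positively independent} if they freely generate a free semigroup. For simplicial buildings our results combine to the following statement.

\begin{theorem}\label{thm:combined}
For all positive integers $m$ and $b$ there are numbers $N(m)$ and $N(m,b)$ with the following property. Let $G=\langle S\rangle$ act with finite point stabilizers on a simplicial affine building of dimension $m$, and assume that $G$ is not virtually abelian. Then:
\begin{enumerate}
\item $S^{N(m)}$ contains two positively independent elements.
\item If all point stabilizers have order at most $b$, then $S^{N(m,b)}$ contains two independent elements.
\end{enumerate}
\end{theorem}

The building may be reducible and need not be locally finite. The action need not be cocompact.

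We work more generally with metrically complete $\R$--buildings. Their \emph{type} is a pair $(E,W)$, where $W$ is a finite reflection group on a Euclidean space $E$ of dimension $m$. Groups act by isometries preserving types at infinity, see Section~\ref{sec:defs}. We put
$$M:=|W|^m.$$

The first Main Result concerns the ultraproduct $\up X$ of a sequence of such buildings, which is a $\Lambda$--building over the field $\Lambda=\uR$ of hyperreal numbers. A \emph{Schottky system} consists of four elements $a_1,\dots,a_4$ satisfying finitely many metric inequalities (Definition~\ref{def:schottky}). These force $a_1a_2^{-1}$ and $a_3a_4^{-1}$ to be independent in almost every factor.

\begin{Main}\label{mr1}
Let groups $G_n$ act on buildings $X_n$ of type $(E,W)$, and let $\Gamma$ be a finitely generated subgroup of the ultraproduct $\up G$. Then one of the following holds.
\begin{enumerate}
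\item $\Gamma$ contains a Schottky system for its action on $\up X$.
\item There are a subgroup $\Gamma_0\leq\Gamma$ of index at most $M$, an internal flat $F:\uR^k\to\up X$ with $0\leq k\leq m$, and a homomorphism $\chi:\Gamma_0\to\uR^k$ such that
$$\gamma F(0)=F(\chi(\gamma))\quad\text{for all }\gamma\in\Gamma_0.$$
\end{enumerate}
\end{Main}

The equality in the second case is exact, with no infinitesimal error. This is why it carries algebraic information back to the groups $G_n$, and it leads to the uniform Tits alternative.

\begin{Main}\label{mr2}
For every type $(E,W)$ and every $b$ there is a number $N$ with the following property. If $G=\langle S\rangle$ acts on a building of type $(E,W)$ with point stabilizers of order at most $b$, then either $G$ is virtually abelian or $S^N$ contains two independent elements.
\end{Main}

For free semigroups no assumption on the stabilizers is needed. We say that a group \emph{translates a flat} if it leaves a flat invariant and acts on it by translations. The flat may be a point.

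\begin{Main}\label{mr3}
For every type $(E,W)$ there is a number $N$ with the following property. If $G=\langle S\rangle$ acts on a building of type $(E,W)$, then either a subgroup of index at most $N$ translates a flat, or $S^N$ contains two positively independent elements.
\end{Main}

The three results are proved in Sections~\ref{sec:first} to~\ref{sec:third}. The numbers $N$ come from compactness arguments and are not explicit. The first Main Result is proved for ultraproducts only, and we make no claim about arbitrary $\Lambda$--buildings.

Apart from standard geometry of buildings and Kingman's ergodic theorem, we rely on Izeki's theorem on random walks of zero drift \cite{Iz}. It was applied to fixed point problems by Izeki and Karlsson \cite{IK}. Lemma~\ref{lem:straight} is a version of the local-to-global principle of Kapovich, Leeb and Porti \cite{KLP}. Finding free subgroups by independent random walks is a familiar idea for linear groups, see \cite{Ao}.

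\subsection{Applications}

The following consequences are proved in Section~\ref{sec:apps}.

\subsubsection*{Growth and non-amenability}
A finitely generated group acting on a building either virtually translates a flat or has uniform exponential growth, with a bound depending only on the type. Under the hypothesis of the second Main Result, a group which is not virtually abelian is uniformly non-amenable.

\subsubsection*{Fixed point theorems}
If all words of some bounded length in the generators have fixed points, then the whole group has one. This holds in every $\R$--building, complete or not. Without the bound it was known in the linear case \cite{Pa2}, for types $\tilde A_2$ and $\tilde C_2$ \cite{SST}, and for two-dimensional complexes \cite{NOP}. We also compare the joint displacement of $S$ with the translation lengths of short words. Breuillard and Fujiwara \cite{BF} proved an inequality of this kind for Bruhat--Tits buildings and asked about arbitrary affine buildings.

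\subsection{Two examples}

The first example shows why one asymptotic cone is not enough. Let the free group on $u,v$ act on $X_n=T\times\R$, where $T$ is its Cayley tree and both generators translate $\R$ by $n$. If we divide the metric by $n$ and pass to the limit, the group merely translates a line. The free subgroups become visible only when we split off this line and return to scale $1$. The proof of the first Main Result repeats this step at most $m$ times.

The second example shows that $N$ has to depend on $b$ in the second Main Result. The group
$$G_n=\langle a,t\mid a^2,\ [a,t^iat^{-i}]\text{ for }1\leq i\leq n\rangle$$
is an HNN extension of $(\Z/2)^{n+1}$, so it acts on a tree with finite stabilizers. It maps onto $\Z/2\wr\Z$ and is therefore not virtually abelian. Each relation of the metabelian group $\Z/2\wr\Z$ holds in $G_n$ for large $n$. So, given $N$, no two words of length at most $N$ are independent in $G_n$ once $n$ is large.

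\section{Preliminaries}

We collect the facts about buildings and ultraproducts that we need. For CAT(0) spaces we refer to \cite{BH}.

\subsection{Definition of buildings and types}\label{sec:defs}

Fix $(E,W)$ and a closed Weyl chamber $C\subset E$. We allow $W$ to fix non-zero vectors. A \emph{building of type $(E,W)$} is an $\R$--building modeled on $E$ with affine Weyl group $W\ltimes E$, equipped with its maximal atlas and its Euclidean metric $d$. Unless stated otherwise it is metrically complete. These are the Euclidean buildings of Kleiner and Leeb \cite{KL}; the definitions are compared in \cite{Pa}.

For points $x,y$ of a building $X$, read the vector $y-x$ in a chart of an apartment containing both. Let $\sigma(x,y)$ be the unique element of $C$ in its $W$--orbit. Then $|\sigma(x,y)|=d(x,y)$. The \emph{type} of the oriented segment $[x,y]$ is the unit vector $\sigma(x,y)/d(x,y)$. Rays and oriented lines have types in the same way. \emph{All group actions on buildings are assumed to preserve $\sigma$.}

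A \emph{flat} is an isometric embedding of some $\R^k$, or its image. An isometry is \emph{hyperbolic} if it translates a line by a positive amount. We write $g^+$ and $g^-$ for the attracting and the repelling end of such a line.

\subsection{Local and global structure}

\begin{prop}\label{prop:facts}
Let $X$ be a building of type $(E,W)$.
\begin{enumerate}
\item\label{f:cat} $X$ is CAT(0). Every segment, ray and flat lies in an apartment. Asymptotic rays have the same type, so points of the visual boundary $\partial X$ have types.
\item\label{f:germ} Two segments issuing from the same point have initial subsegments in a common apartment.
\item\label{f:par} The union of the flats parallel to a flat $F:\R^k\to X$ is a closed convex subset $\R^k\times Y$. Any two of its points lie in an apartment of the form $\R^k\times A$ with $A\subset Y$. If $F$ is a line of type $\theta$, these sets $A$ make $Y$ a building of type $(\theta^\perp,W_\theta)$, where $W_\theta$ is the stabilizer of $\theta$.
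\item\label{f:ss} An isometry of $X$ without fixed point is hyperbolic.
\item\label{f:helly} If any $m+1$ members of a finite family of closed convex subsets have a common point, then all of them do.
\item\label{f:tel} Closed convex subsets of $X$ have finite telescopic dimension.
\end{enumerate}
\end{prop}
\begin{proof}
See \cite[Section 4]{KL} and \cite{Pa} for items \ref{f:cat} to \ref{f:par}, and \cite{Pa} for item \ref{f:ss}. The last two hold because $X$ has geometric dimension $m$, see \cite{Kl,Iv} and \cite{CL} respectively.
\end{proof}

In item \ref{f:par} we call $\R^k\times Y$ the \emph{parallel set} of $F$, and we identify $Y$ with the subset $\{0\}\times Y$ containing $F(0)$. The translations of the factor $\R^k$ preserve $\sigma$ on the parallel set, because they preserve each apartment $\R^k\times A$.

For a unit vector $\theta\in C$ let $\alpha(\theta)$ be the least non-zero angle between $\theta$ and a vector of $W\theta$. Put $\alpha(\theta)=\pi$ if $W$ fixes $\theta$.

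\begin{lemma}\label{lem:branch}
Two segments of type $\theta$ issuing from the same point either share an initial subsegment or make an angle of at least $\alpha(\theta)$. If $c,c':[0,L]\to X$ are geodesics of type $\theta$ with $c(0)=c'(0)$, then $c(t)=c'(t)$ whenever
$$0\leq t\leq L-\frac{d(c(L),c'(L))}{2\sin(\alpha(\theta)/2)}.$$
\end{lemma}
\begin{proof}
The first claim follows from item \ref{f:germ} above. Let $[0,t_0]$ be the interval on which $c$ and $c'$ agree. If $t_0<L$, they separate at an angle of at least $\alpha(\theta)$. The CAT(0) law of cosines gives $d(c(L),c'(L))\geq 2(L-t_0)\sin(\alpha(\theta)/2)$.
\end{proof}

Let $\beta_\xi$ be a Busemann function of $\xi\in\partial X$, decreasing along rays to $\xi$. Apply the law of cosines to $x$, $y$ and a point tending to $\xi$ along the ray from $x$. This gives
\begin{equation}\label{eq:bus}
\beta_\xi(y)-\beta_\xi(x)\geq -d(x,y)\cos\angle_x(y,\xi).
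\end{equation}
Adding the same inequality with $x$ and $y$ exchanged, we get for $x\neq y$
\begin{equation}\label{eq:angles}
\angle_x(y,\xi)+\angle_y(x,\xi)\leq\pi.
\end{equation}

\begin{lemma}\label{lem:subadd}
For every unit vector $\theta\in C$, the function $\langle\sigma(\cdot,\cdot),\theta\rangle$ satisfies the triangle inequality.
\end{lemma}
\begin{proof}
Let $\xi$ have type $\theta$. We have $\langle\lambda,w\theta\rangle\leq\langle\lambda,\theta\rangle$ for $\lambda\in C$ and $w\in W$. So \eqref{eq:bus} and item \ref{f:germ} give $\beta_\xi(x)-\beta_\xi(y)\leq\langle\sigma(x,y),\theta\rangle$. Equality holds for a suitable $\xi$ in the boundary of an apartment containing $x$ and $y$. Hence $\langle\sigma(x,y),\theta\rangle$ is the maximum of $\beta_\xi(x)-\beta_\xi(y)$ over all $\xi$ of type $\theta$, and the lemma follows.
\end{proof}

\subsection{Ultraproducts and base change}

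Fix a non-principal ultrafilter on $\N$, to which the words ``almost all'' refer. The ultraproduct of a sequence $(X_n)$ is denoted by $\up X$. Subsets and maps are \emph{internal} if they are ultraproducts of subsets and maps. Geodesics, flats, balls and apartments in $\up X$ are always meant to be internal. By {\L}o\'s's theorem, a first order statement about internal objects is true if and only if it is true for almost all $n$. We also use \emph{overspill}: an internal subset of ${}^*\N$ containing $\N$ contains an infinite number.

Elements of $\R$ and $E$, viewed as constant sequences, are called \emph{standard}. For $s\geq0$ and $t>0$ in $\uR$ we write $s=O(t)$ if $s\leq Kt$ for some $K\in\N$. We write $s\ll t$ if $Ks<t$ for all $K\in\N$. A bounded element of $\uR$ or $\up E$ is infinitely close to a unique standard one, its \emph{standard part}.

If the $X_n$ are buildings of type $(E,W)$, then $\up X$ is an $\uR$--building \cite[Section 6.1]{SS}. Let $p\in\up X$ and $0<r\in\uR$. The points at distance $O(r)$ from $p$ form a fiber of a base change functor. A second base change identifies points at distance $\ll r$. We call the result $\Cone(\up X,p,r)$ and give it the standard part of $d/r$ as metric. It is the ultralimit of the pointed spaces $(X_n,d/r_n,p_n)$. It is a complete building of type $(E,W)$, and its function $\sigma$ is the standard part of $\sigma/r$, see \cite[Theorem 5.1.1]{KL}.

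\section{Proof of the first Main Result}\label{sec:first}

We first show that a sequence of almost aligned points with steps of almost constant type cannot return (Lemma~\ref{lem:straight}). Together with random walks this gives an alternative for real buildings (Proposition~\ref{prop:onescale}).

In the ultraproduct, the absence of Schottky systems then yields a fixed point or a long segment which is almost fixed (Lemma~\ref{lem:segment}). Near the middle of such a segment the action splits off a line exactly (Lemma~\ref{lem:split}). We repeat the argument in the complementary factor, at whatever scale it requires.

\subsection{Straight sequences}

\begin{lemma}\label{lem:straight}
For every unit vector $\theta\in C$ there is an $\eps=\eps(\theta)>0$ with the following property. Let $r>0$, and let $x_0,\dots,x_l$ be points of a building of type $(E,W)$ such that
$$|\sigma(x_i,x_{i+1})-r\theta|\leq\eps r\quad\text{and}\quad d(x_i,x_{i+2})\geq(2-\eps)r$$
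for all applicable $i$. Then $d(x_0,x_l)\geq(l-4)r/2$.
\end{lemma}
\begin{proof}
Choose $\eta>0$ with $4\eta<\alpha(\theta)$ and $\cos2\eta>3/4$. Choose $\eps<1/6$ so small that the following hold.
\begin{itemize}
\item Every vector within $\eps$ of $\theta$ makes an angle of at most $\eta$ with $\theta$.
\item If a Euclidean triangle has two sides of length in $[\frac{1-\eps}2,\frac{1+\eps}2]$ and a third of length at least $1-2\eps$, then the angles adjacent to the third side are at most $\eta$.
\end{itemize}
We may assume $l>4$. Let $z_i$ be the midpoint of $[x_i,x_{i+1}]$. The triangle inequality gives $d(z_i,z_{i+1})\geq(1-2\eps)r$. By angle comparison,
\begin{equation}\label{eq:mid}
\angle_{z_i}(x_{i+1},z_{i+1})\leq\eta\quad\text{and}\quad\angle_{z_{i+1}}(x_{i+1},z_i)\leq\eta.
\end{equation}
In the boundary of an apartment containing $[x_i,x_{i+1}]$ we find a point $\xi_i$ of type $\theta$ with $\angle_{z_i}(x_{i+1},\xi_i)\leq\eta$. Put $\xi=\xi_{l-1}$.

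We claim that $\angle_{z_i}(x_{i+1},\xi)\leq\eta$ for all $i<l$, and argue by descending induction. Assume the claim for $i+1$. The directions from $z_{i+1}$ to $x_{i+1}$ and to $x_{i+2}$ are opposite. So \eqref{eq:mid} gives
\begin{equation}\label{eq:back}
\angle_{z_{i+1}}(z_i,\xi)\geq\pi-2\eta.
\end{equation}
By \eqref{eq:angles} we get $\angle_{z_i}(z_{i+1},\xi)\leq2\eta$, and hence $\angle_{z_i}(\xi,\xi_i)\leq4\eta<\alpha(\theta)$. This angle is zero by Lemma~\ref{lem:branch}. The claim for $i$ follows.

Thus \eqref{eq:back} holds for all $i\leq l-2$, and \eqref{eq:bus} yields
$$\beta_\xi(z_i)-\beta_\xi(z_{i+1})\geq(1-2\eps)\,r\cos2\eta\geq r/2.$$
Therefore $d(z_0,z_{l-1})\geq(l-1)r/2$. Passing to $x_0$ and $x_l$ costs at most $(1+\eps)r$.
\end{proof}

\begin{definition}\label{def:schottky}
Let a group act on a subset $Y$ of a building, preserving $\sigma$. Elements $a_1,\dots,a_4$ form a \emph{Schottky system} if there are $x\in Y$, $r>0$ and a unit vector $\theta\in C$ such that, with $\eps=\eps(\theta)$,
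$$|\sigma(x,a_i^{\pm1}x)-r\theta|<\eps r,\qquad d(x,a_i^{-1}a_jx)>(2-\eps)r,\qquad d(x,a_ia_j^{-1}x)>(2-\eps)r$$
for all $i\neq j$. For an action on $\up X$ we use the same inequalities, with $x\in\up X$, $0<r\in\uR$ and $\theta$ standard.
\end{definition}

By {\L}o\'s's theorem, a Schottky system for $\up X$ is represented by Schottky systems for almost all $X_n$.

\begin{lemma}\label{lem:free}
Let $a_1,\dots,a_4$ be a Schottky system in a real building. Put $u=a_1a_2^{-1}$ and $v=a_3a_4^{-1}$. A reduced word $w$ of length $l$ in $u$ and $v$ satisfies $d(x,wx)\geq(l-2)r$. In particular $u$ and $v$ are independent and have no fixed points.
\end{lemma}
\begin{proof}
Write $w=s_1\cdots s_{2l}$, where the letters are alternately of the form $a_i$ and $a_j^{-1}$. Consecutive letters have different indices, so Lemma~\ref{lem:straight} applies to the points $s_1\cdots s_ix$. The estimate shows that the kernel of the action of the abstract free group is finite, and hence trivial. It also shows that $u$ and $v$ have unbounded orbits.
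\end{proof}

\subsection{The alternative at one scale}

Let a finitely generated group $\Gamma$ act by isometries on a metric space $Y$. Let $Z_j$ be the product of $j$ independent random elements, each uniformly distributed on a fixed finite symmetric generating set. The \emph{drift} is the almost sure limit of $d(x,Z_jx)/j$. It does not depend on $x\in Y$. We need the following case of the main theorem of \cite{Iz}.

\begin{theorem}[Izeki]\label{thm:izeki}
Let $Y$ be a complete CAT(0) space of finite telescopic dimension. If the drift is zero, then $\Gamma$ fixes a point of $\partial Y$ or leaves a flat in $Y$ invariant, possibly a point.
\end{theorem}

For the rest of this subsection, $Y$ is a non-empty closed convex subset of a building, and $\Gamma$ acts on $Y$ preserving $\sigma$. The action need not extend to the building.

\begin{lemma}\label{lem:drift}
If the drift is positive, then $\Gamma$ contains a Schottky system.
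\end{lemma}
\begin{proof}
Fix $x\in Y$. By Lemma~\ref{lem:subadd} and Kingman's subadditive ergodic theorem, $\langle\sigma(x,Z_jx),\theta\rangle/j$ converges almost surely to a constant for each unit vector $\theta\in C$. These vectors span $E$. So $\sigma(x,Z_jx)/j$ converges almost surely to a constant vector $\lambda\in C$, whose norm is the drift.

Let $a_1,\dots,a_4$ be independent copies of $Z_j$. By symmetry, $a_i^{-1}$ has the law of $Z_j$. For $i\neq i'$, both $a_i^{-1}a_{i'}$ and $a_ia_{i'}^{-1}$ have the law of $Z_{2j}$. Put $\theta=\lambda/|\lambda|$ and $r=j|\lambda|$. Each of the finitely many inequalities in Definition~\ref{def:schottky} holds with probability tending to $1$ as $j\to\infty$.
\end{proof}

\begin{prop}\label{prop:onescale}
One of the following holds.
\begin{enumerate}
\item The commutator subgroup $[\Gamma,\Gamma]$ contains a Schottky system.
\item $\Gamma$ fixes a point of $Y$.
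\item A subgroup of index at most $|W|$ fixes a point of $\partial Y$.
\end{enumerate}
\end{prop}
\begin{proof}
Assume that the drift is positive. Lemmas~\ref{lem:drift} and \ref{lem:free} provide elements $u$ and $v$. Put $u'=uvu^{-1}v^{-1}$ and $v'=u^{-1}v^{-1}uv$. The four words $u'^{\pm1},v'^{\pm1}$ begin with four different letters. So a reduced word of length $l$ in $u',v'$ is a reduced word of length $4l$ in $u,v$, and it moves $x$ by at least $(4l-2)r$. The simple random walk on a free group of rank two has positive speed. Hence $\langle u',v'\rangle\leq[\Gamma,\Gamma]$ has positive drift, and Lemma~\ref{lem:drift} gives the first case.

If the drift is zero, we apply Theorem~\ref{thm:izeki}. The only case to discuss is that of an invariant flat of positive dimension. It lies in an apartment, so its boundary contains at most $|W|$ points of each type. As $\Gamma$ preserves types, its orbits in this boundary have at most $|W|$ elements.
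\end{proof}

\subsection{Splitting off a line}

From now on $\Gamma$ is as in the first Main Result.

\begin{definition}\label{def:red}
A \emph{reduction of order $k$} consists of the following data.
\begin{itemize}
\item A subgroup $\Gamma_k\leq\Gamma$ of index at most $|W|^k$.
\item A flat $F:\uR^k\to\up X$ whose coordinate axes have standard types. We write $\uR^k\times Y$ for its parallel set and put $y=F(0)\in Y$.
\item A positive $\rho\in\uR$. We put $Y_\rho=\{z\in Y:d(y,z)\ll\rho\}$.
\item A homomorphism $\chi:\Gamma_k\to\uR^k$ and an action $(\gamma,z)\mapsto\gamma\star z$ of $\Gamma_k$ on $Y_\rho$ such that
\begin{equation}\label{eq:red}
\gamma z=(\chi(\gamma),\gamma\star z)\quad\text{for all }\gamma\in\Gamma_k,\ z\in Y_\rho.
\end{equation}
\end{itemize}
\end{definition}

The map $z\mapsto\gamma\star z$ is the composite of $\gamma$ with the translation by $-\chi(\gamma)$. It therefore preserves $\sigma$, and it is internal on every internal subset of $Y_\rho$. If $\gamma\in[\Gamma_k,\Gamma_k]$, then $\gamma\star z=\gamma z$.

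A reduction of order $0$ exists. Take $Y=\up X$, any point $y$, and $\rho$ infinitely larger than the displacements of $y$ under the generators of $\Gamma$. In the next two lemmas we fix a reduction of order $k$.

\begin{lemma}\label{lem:segment}
Assume that $\Gamma$ contains no Schottky system and that the action $\star$ has no fixed point in $Y_\rho$. Then there are a subgroup $\Gamma'\leq\Gamma_k$ of index at most $|W|$ and distinct points $p,q\in Y_\rho$ such that
\begin{equation}\label{eq:long}
d(p,\gamma\star p)\ll d(p,q)\quad\text{and}\quad d(q,\gamma\star q)\ll d(p,q)\quad\text{for all }\gamma\in\Gamma'.
\end{equation}
\end{lemma}
\begin{proof}
It suffices to check \eqref{eq:long} on generators of $\Gamma'$. Let $f(z)$ be the maximum of $d(z,s\star z)$, where $s$ runs through a finite generating set of $\Gamma_k$. By assumption $f$ is positive on $Y_\rho$. Put $\delta=f(y)$ and $R=\sqrt{\delta\rho}$, so that $\delta\ll R\ll\rho$.

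The closed ball $B$ of radius $R$ about $y$ in $Y$ is an internal subset of $Y_\rho$. In almost every factor, $f$ is represented by a continuous convex function on a closed ball of a complete CAT(0) space. Such a function attains its minimum. So $f$ attains its minimum $\delta'$ on $B$ at some point $p$, and $0<\delta'\leq\delta$.

If $\delta\ll d(y,p)$, we take $\Gamma'=\Gamma_k$ and $q=y$. So assume $d(y,p)=O(\delta)$. Then all points of $Y$ at distance $O(\delta')$ from $p$ lie in $B$. Their image $Y_\infty$ in $\Cone(\up X,p,\delta')$ is closed and convex. Since $f(p)=\delta'$, the action $\star$ induces an action of $\Gamma_k$ on $Y_\infty$ preserving $\sigma$. We apply Proposition~\ref{prop:onescale} to it.

There is no fixed point, because $f\geq\delta'$ on $B$. Suppose that $[\Gamma_k,\Gamma_k]$ contains a Schottky system for $Y_\infty$. The defining inequalities are strict, so they hold for a lift of $x$ to $Y$, with $r\delta'$ in place of $r$. On $[\Gamma_k,\Gamma_k]$ the action $\star$ is the original action. We would obtain a Schottky system for $\up X$, contrary to assumption.

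Hence a subgroup $\Gamma'$ of index at most $|W|$ fixes a point $\xi\in\partial Y_\infty$. Let $f'$ be defined like $f$, using a finite generating set of $\Gamma'$, and choose $K\in\N$ with $f'(p)\leq(K-1)\delta'$. The displacement of an isometry fixing $\xi$ does not increase along a ray to $\xi$. By lifting points of the ray from $p$ to $\xi$, we find for each $j\in\N$ a point $q\in B$ with
$$d(p,q)\geq j\delta'\quad\text{and}\quad f'(q)\leq K\delta'.$$
By overspill such a point also exists for some infinite $j$. It satisfies \eqref{eq:long}.
\end{proof}

\begin{lemma}\label{lem:split}
Let $\Gamma'\leq\Gamma_k$ have index at most $|W|$, and let $p\neq q$ in $Y_\rho$ satisfy \eqref{eq:long}. Then there is a reduction of order $k+1$ with group $\Gamma'$.
\end{lemma}
\begin{proof}
Put $D=d(p,q)$ and let $y'$ be the midpoint of $[p,q]$. Since $D\ll\rho$, all points of $Y$ at distance $O(D)$ from $y'$ lie in $Y_\r$.

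We first replace $[p,q]$ by a line of standard type. Choose an apartment $\uR^k\times A$ containing $p$ and $q$, and a chart for it. In this chart the coordinate axes of $F$ have standard directions, since their types are standard and $W$ is finite. They span a subspace $V\subset E$, and $A$ is an affine subspace parallel to ${}^*V^\perp$. The standard part $e$ of the unit vector $(q-p)/D$ lies in $V^\perp$. So $c(t)=y'+te$ is a line in $Y$, and both of its orientations have standard type.

The points $c(-D/2)$ and $c(D/2)$ are at distance $\ll D$ from $p$ and $q$ respectively. By \eqref{eq:long} and convexity, every $\gamma\in\Gamma'$ moves each of $c(\pm D/2)$ and $y'$ by an amount $\ll D$.

For $z\in Y$ let $c_z^+$ and $c_z^-$ be the rays from $z$ to the two ends of $c$. They lie in $Y$. We claim that for $\gamma\in\Gamma'$ and $d(z,y')\ll D$,
\begin{equation}\label{eq:flow}
\gamma\star c_z^\pm(t)=c_{\gamma\star z}^\pm(t)\qquad\text{for }0\leq t\leq D/4.
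\end{equation}
Indeed, for $0\leq t\leq D/2$ both sides are geodesics of the same standard type starting at $\gamma\star z$. We have $d(c_z^\pm(t),c(\pm t))\leq d(z,y')$, and likewise for $\gamma\star z$. So both geodesics end at distance $\ll D$ from $c(\pm D/2)$. Lemma~\ref{lem:branch} now gives \eqref{eq:flow}, because $\sin(\alpha(\theta)/2)$ is a positive real number when $\theta$ is standard.

Let $\uR\times Y'$ be the union of the lines in $Y$ parallel to $c$, where $c(t)=(t,y')$. A point $z\in Y$ belongs to it if and only if $c_z^+$ and $c_z^-$ make an angle $\pi$. Put
$$\Omega=\{t\in\uR:|t|\ll D\}\quad\text{and}\quad Y'_D=\{z\in Y':d(z,y')\ll D\}.$$
By \eqref{eq:flow}, the action $\star$ of $\Gamma'$ preserves $\Omega\times Y'_D$ and commutes there with the translations by elements of $\Omega$. Hence it has the form
$$\gamma\star(t,z)=(t+\chi'(\gamma,z),\ \gamma\circ z).$$
The squared distance between the images of $(t,z)$ and $(0,z')$ equals $t^2+d(z,z')^2$ for every $t\in\Omega$. Comparing the terms linear in $t$ shows that $\chi'(\gamma,z)=\chi'(\gamma,z')$. So $\chi'$ depends only on $\gamma$. It follows that $\chi'$ is a homomorphism and that $\circ$ is an action of $\Gamma'$ on $Y'_D$.

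The flat $(s,t)\mapsto(s,c(t))$ has dimension $k+1$, coordinate axes of standard types and parallel set $\uR^{k+1}\times Y'$. For $z\in Y'_D$, equation \eqref{eq:red} becomes
$$\gamma z=(\chi(\gamma),\chi'(\gamma),\gamma\circ z).$$
This is a reduction of order $k+1$, with $D$ in the role of $\rho$.
\end{proof}

We can now finish the proof of the first Main Result. Assume that $\Gamma$ contains no Schottky system. Flats have dimension at most $m$, so there is a reduction of maximal order $k\leq m$. By Lemmas~\ref{lem:segment} and \ref{lem:split}, its action $\star$ fixes a point $z\in Y_\rho$. By \eqref{eq:red}, the group $\Gamma_k$, the flat $t\mapsto(t,z)$ and the homomorphism $\chi$ are as required.

\section{Proof of the second Main Result}\label{sec:second}

We apply the first Main Result to an ultraproduct of counterexamples. The generating sets may have unbounded size, so the limit group need not be finitely generated. Two elementary lemmas take care of this. The \emph{FC-center} of a group is the subgroup of elements with finite conjugacy class.

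\begin{lemma}\label{lem:fc}
A finitely generated group whose FC-center has finite index is virtually abelian.
\end{lemma}
\begin{proof}
The FC-center $H$ is finitely generated. The centralizer of each generator has finite index, so the center of $H$ has finite index.
\end{proof}

\begin{lemma}\label{lem:local}
Assume that every finitely generated subgroup of a group $H$ has a subgroup of index at most $M$ whose commutator subgroup has order at most $b$. Then so does $H$.
\end{lemma}
\begin{proof}
For finitely generated $\Gamma\leq H$, the subgroups of $\Gamma$ with this property form a non-empty finite set. Intersection with smaller subgroups turns these sets into an inverse system. Its limit is non-empty. The union of a compatible family has index at most $M$ in $H$ and commutator subgroup of order at most $b$.
\end{proof}

Suppose that the second Main Result fails for $(E,W)$ and $b$. Then there are groups $G_n=\langle S_n\rangle$ acting on buildings $X_n$ with stabilizers of order at most $b$, such that $G_n$ is not virtually abelian and $S_n^n$ contains no two independent elements.

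Let $H\leq\up G$ be the subgroup generated by the set $\up S$. Each element of $H$ is represented by words of bounded length. By Lemma~\ref{lem:free}, $H$ contains no Schottky system. By {\L}o\'s's theorem, its point stabilizers in $\up X$ have order at most $b$.

Apply the first Main Result to a finitely generated subgroup $\Gamma\leq H$. The group $[\Gamma_0,\Gamma_0]$ lies in the kernel of $\chi$ and so fixes $F(0)$. It therefore has order at most $b$. Lemma~\ref{lem:local} yields a subgroup $H_0\leq H$ of index at most $M$ with $|[H_0,H_0]|\leq b$. Every element of $H_0$ has at most $b$ conjugates in $H_0$, and hence at most $Mb$ conjugates in $H$.

Let $t_1=1,t_2,\dots,t_l$ represent the right cosets of $H_0$ in $H$. The following statement is true in $\up G$.
\begin{quote}
For each $s\in\up S$ and each $i$ there is a $j$ such that $t_ist_j^{-1}$ belongs to a set of at most $Mb$ elements which is stable under conjugation by $\up S$.
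\end{quote}
It is of first order, so it holds for almost all $(G_n,S_n)$, with representatives $t_{i,n}$ of the $t_i$. Fix such an $n$ with $t_{1,n}=1$, and let $H_n$ be the FC-center of $G_n$. The statement shows that $\bigcup_iH_nt_{i,n}$ is stable under right multiplication by $S_n$. So this union is $G_n$, and $H_n$ has finite index. By Lemma~\ref{lem:fc} the group $G_n$ is virtually abelian. This contradiction proves the second Main Result.

\section{Proof of the third Main Result}\label{sec:third}

We first find a hyperbolic element of bounded word length (Proposition~\ref{prop:short}). If one of its ends has a large orbit, we obtain a free semigroup (Proposition~\ref{prop:orbit}). Otherwise a subgroup of bounded index preserves its parallel set, and we use induction on the dimension.

We start with a ping-pong argument which is well known for trees, compare \cite{BdH,BF}.

\begin{lemma}\label{lem:pingpong}
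Let $u,v$ be isometries of a complete CAT(0) space, and let $y$ be a point with $uy=vy\neq y$. Assume that $uy$ is the midpoint of both $[y,u^2y]$ and $[y,v^2y]$. Then $u$ and $v$ are hyperbolic. If $u^+\neq v^+$, they are positively independent.
\end{lemma}
\begin{proof}
The translates of $[y,uy]$ under $\langle u\rangle$ form a local geodesic, hence an axis of $u$. The same holds for $v$. Put $L=d(y,uy)$.

For boundary points $\xi,\xi'$ let $(\xi|\xi')\in[0,\infty]$ be the length of the common part of the rays from $y$ to $\xi$ and to $\xi'$. Then $(\xi|\xi'')\geq\min\{(\xi|\xi'),(\xi'|\xi'')\}$.

Let $U$ be the set of $\xi$ whose ray from $y$ passes through $uy$. For $\xi\in U$, the segment $[y,uy]$ followed by the $u$--image of this ray is a local geodesic. So it is the ray from $y$ to $u\xi$. The same holds for $v$. Thus $u$ and $v$ map $U$ into itself and increase $(\cdot|\cdot)$ on $U$ by $L$.

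Put $t=(u^+|v^+)$, so that $L\leq t<\infty$. Consider
$$B=\{\xi:(\xi|u^+)\geq t\}=\{\xi:(\xi|v^+)\geq t\}\subset U.$$
Points of $uB$ satisfy $(\xi|u^+)>t$, and points of $vB$ satisfy $(\xi|v^+)>t$. So $uB$ and $vB$ are disjoint non-empty subsets of $B$. Hence distinct positive words in $u$ and $v$ act differently.
\end{proof}

\begin{prop}\label{prop:short}
There is a number $N_1$, depending only on the type, with the following property. If $G=\langle S\rangle$ acts on a building without a global fixed point, then $S^{N_1}$ contains a hyperbolic element.
\end{prop}
\begin{proof}
By item \ref{f:helly} of Proposition~\ref{prop:facts}, some $m+1$ elements of $S$, not necessarily distinct, have no common fixed point. Suppose that the proposition fails. By item \ref{f:ss} there is then, for each $n$, an $(m+1)$--tuple of isometries of a building $X_n$ without a common fixed point, such that every word of length at most $n$ in them has a fixed point. Let $\Gamma$ be generated by the ultraproduct of these tuples.

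Every element of $\Gamma$ has a fixed point in almost all $X_n$. So $\Gamma$ contains no Schottky system, and we are in the second case of the first Main Result. Put $y=F(0)$. If $\chi(\gamma)\neq0$, then $\gamma y\neq y$ is the midpoint of $[y,\gamma^2y]$, and $\gamma$ is hyperbolic in almost all $X_n$. Hence $\chi=0$, and the orbit $\Gamma y$ is finite.

By {\L}o\'s's theorem, for almost all $n$ our tuple permutes a non-empty finite subset of $X_n$. It fixes the circumcenter of this set, a contradiction.
\end{proof}

\begin{prop}\label{prop:orbit}
There is a number $N_2$, depending only on the type, with the following property. Let $g,h_0,\dots,h_M$ be elements of a group acting on a building. Assume that $g$ is hyperbolic and that the points $h_ig^+$ are pairwise distinct. Then two words of length at most $N_2$ in these elements and their inverses are positively independent.
\end{prop}
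\begin{proof}
Otherwise take a counterexample for each value $n$ of $N_2$, and let $\Gamma=\langle g,h_0,\dots,h_M\rangle$ be generated by their ultraproduct. By Lemma~\ref{lem:free} it contains no Schottky system. Let $\Gamma_0$, $F$ and $\chi$ be given by the first Main Result, and put $y=F(0)$.

Since $\Gamma_0$ has index at most $M$, it contains a positive power $u$ of $g$ and an element $h=h_i^{-1}h_j$ with $i\neq j$. Put $v=huh^{-1}$. Then $\chi(v)=\chi(u)$, and this vector is non-zero because $u$ has no fixed point. So $uy=vy\neq y$ is the midpoint of both $[y,u^2y]$ and $[y,v^2y]$.

The same holds in almost all $X_n$, where moreover $v^+=hg^+\neq g^+=u^+$. By Lemma~\ref{lem:pingpong}, the fixed words $u$ and $v$ are positively independent for almost all $n$. This is a contradiction.
\end{proof}

We now prove the third Main Result by induction on $m$. We use Schreier's lemma in the following form: a subgroup $H$ of index at most $l$ in $\langle S\rangle$ is generated by $H\cap S^{2l-1}$.

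If $G$ has a fixed point, and in particular if $m=0$, there is nothing to prove. Otherwise let $g\in S^{N_1}$ be hyperbolic. The sets $S^jg^+$ grow strictly until they exhaust the orbit $Gg^+$. So if this orbit has more than $M$ points, then $S^Mg^+$ has at least $M+1$ points, and Proposition~\ref{prop:orbit} gives positively independent elements of bounded length. The same applies to $g^-=(g^{-1})^+$.

We may therefore assume that the subgroup $G_1$ fixing $g^+$ and $g^-$ has index at most $M^2$. It preserves the parallel set $\R\times Y$ of an axis of $g$. It acts as a product, by translations on $\R$ and by isometries on $Y$. Let $\theta$ be the type of the axis. Then $Y$ is a building of type $(\theta^\perp,W_\theta)$ and dimension $m-1$. Up to isomorphism only finitely many such types occur as $\theta$ varies.

We check that $G_1$ preserves the function $\sigma$ of $Y$. Let $\lambda,\lambda'\in\theta^\perp$ be the vectors representing a pair of points of $Y$ and its image under an element of $G_1$. Since $G_1$ preserves $\sigma$ in $X$, the vectors $t\theta+\lambda$ and $t\theta+\lambda'$ lie in the same $W$--orbit for every $t\in\R$. One element $w\in W$ serves for two different values of $t$. It then fixes $\theta$ and maps $\lambda$ to $\lambda'$, as required.

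Apply the induction hypothesis to the action on $Y$ of $G_1$, generated by $G_1\cap S^{2M^2-1}$. Either we find positively independent elements of bounded length, or a subgroup of bounded index translates a flat $F'\subset Y$. In the latter case it translates the flat $\R\times F'$ of $X$. This completes the proof.

\section{Applications}\label{sec:apps}

\subsection{Growth and non-amenability}

\begin{proof}[Proof of Theorem~\ref{thm:combined}]
The geometric realization of a simplicial affine building is a building in our sense, and only finitely many types $(E,W)$ occur in dimension $m$. The elements of $G$ which act trivially on the Coxeter diagram preserve $\sigma$. They form a subgroup whose index is bounded in terms of $m$. By Schreier's lemma we may replace $G$ by this subgroup.

The second assertion is now the second Main Result. For the first, suppose that a subgroup of finite index translates a flat. Its commutator subgroup fixes a point and is therefore finite. By Lemma~\ref{lem:fc}, $G$ is virtually abelian, which was excluded. So the third Main Result applies.
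\end{proof}

\begin{cor}
Let $G=\langle S\rangle$ act on a building of type $(E,W)$.
\begin{enumerate}
\item If no subgroup of finite index translates a flat, then $\lim_j|S^j|^{1/j}\geq2^{1/N}$, with $N$ as in the third Main Result.
\item Assume that the point stabilizers have order at most $b$ and that $G$ is not virtually abelian. With $N$ as in the second Main Result, every finite subset $A\subset G$ satisfies
$$\max_{s\in S}|sA\setminus A|\geq\frac{|A|}{2N}.$$
\end{enumerate}
\end{cor}
\begin{proof}
In the first case $|S^{jN}|\geq2^j$. In the second let $u,v\in S^N$ be independent. The edges from $x$ to $ux$ and to $vx$ which have both ends in $A$ form a forest. So there are at most $|A|$ of them, and $|uA\setminus A|+|vA\setminus A|\geq|A|$. Each summand is at most $N\max_s|sA\setminus A|$.
\end{proof}

\subsection{Fixed point theorems}

Put $\ell(g)=\inf_xd(x,gx)$ and $L(S)=\inf_x\max_{s\in S}d(x,sx)$. The next theorem answers the question of Breuillard and Fujiwara for symmetric sets.

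\begin{theorem}
For every type there is a number $N$ such that every action of a group $\langle S\rangle$ on a building of this type satisfies
$$\max_{g\in S^N}\ell(g)\geq L(S)/N.$$
\end{theorem}
\begin{proof}
Otherwise, after rescaling, there are actions on buildings $X_n$ with $L(S_n)=1$ and $\ell(g)<1/n$ for all $g\in S_n^n$. Apply item \ref{f:helly} of Proposition~\ref{prop:facts} to the convex sets $\{x:d(x,sx)\leq1/2\}$. We find $m+1$ elements of $S_n$ such that every point is moved by more than $1/2$ by one of them. Choose $p_n$ with $d(p_n,sp_n)\leq2$ for all $s\in S_n$.

The ultraproduct of these tuples generates a group acting on $\Cone(\up X,p,1)$ without a fixed point. By Proposition~\ref{prop:short} it contains a hyperbolic element $g$. Let $x$ lie on an axis, and write $\sigma(x,gx)=r\theta$ with $r>0$ and $\theta$ a unit vector. For almost all $n$ the points $g_n^ix_n$ satisfy the hypotheses of Lemma~\ref{lem:straight}. Hence $\ell(g_n)\geq r/2$. As $g$ is a fixed word, this is a contradiction.
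\end{proof}

Finally we remove the assumption of completeness. We use Struyve's theorem \cite{St} that a finitely generated group of isometries of an $\R$--building with bounded orbits has a fixed point.

\begin{cor}
Let $X$ be an $\R$--building of type $(E,W)$, not necessarily complete, and let $G=\langle S\rangle$ act on $X$ preserving $\sigma$. If every element of $S^{N_1}$ has a fixed point, then $G$ has a fixed point. Moreover, the second Main Result holds for $X$.
\end{cor}
\begin{proof}
Form the ultrapower of $X$. By \cite{SS}, the space $\hat X=\Cone(\up X,p,1)$ with $p\in X$ is an $\R$--building. It is complete, being an ultralimit, and it contains $X$ equivariantly.

Under the first hypothesis, Proposition~\ref{prop:short} gives a fixed point in $\hat X$. So $G$ has bounded orbits in $X$, and Struyve's theorem applies.

Now assume that the point stabilizers in $X$ have order at most $b$. A finitely generated subgroup fixing a point of $\hat X$ fixes a point of $X$, by the same theorem. Hence the point stabilizers in $\hat X$ also have order at most $b$, and we apply the second Main Result to $\hat X$.
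\end{proof}

\end{document}
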